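\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\End}{\textrm{End}}
\newcommand{\Aut}{\textrm{Aut}}
\newcommand{\dist}{\textrm{dist}}
\begin{document}

\title{{\bf Singular moduli, periodic points and the integers of ring class fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ring generated by the roots of the class equation $H_{-d}(x)$ is compared with the ring of integers of the ring class field $\Omega_f$ of $K=\Q(\sqrt{-d})$. For all but finitely many $K$, and for every conductor $f$, the primes dividing the index are shown to be exactly the prime factors of the order of the Monster which do not split in $K$. This follows from a rigidity theorem, uniform in the characteristic, which recovers an oriented elliptic curve from the $j$-invariants in its class group orbit. The recently established zero-free half-plane for Dirichlet $L$-functions is used to verify the hypothesis of that theorem. For every $d \equiv 7$ (mod $8$) the full ring of integers of $\Omega_f$ is shown to be generated by one unit and one periodic orbit of $F(z)=(-1+\sqrt{1-z^4})/z^2$, and a conjecture of Morton on the discriminants of these periodic points is settled.
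\end{abstract}

\section{Introduction.}

Let $\textsf{R}_{-d}$ be the order of discriminant $-d=d_Kf^2$ in an imaginary quadratic field $K$. Let $h=h(-d)$ be its class number, $\Omega_f$ its ring class field, and $R_{\Omega_f}$ the ring of integers of $\Omega_f$. In \cite{mo} Morton showed that for $d \equiv 7$ (mod $8$) the fields $\Omega_f$ are generated by the periodic points of one algebraic function, much as the cyclotomic fields of odd conductor are generated by the periodic points of $z^2$. \medskip

A root of unity also generates the {\it ring of integers} of its field. A single singular modulus is far from doing so: the discriminant of the class equation $H_{-d}(x)$, studied in \cite{d2} and \cite{gz}, has many prime factors which are unramified in $\Omega_f$. The integral bases in \cite{ct} and \cite{sch} are relative bases for ray class fields, and take the integers of the Hilbert class field as given. In this paper I show that the roots of $H_{-d}(x)$, taken together, do generate $R_{\Omega_f}$, except at primes belonging to the following list \cite{ogg}. \bigskip

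\noindent {\bf Ogg's Theorem.} {\it All the supersingular $j$-invariants in characteristic $p$ lie in $\F_p$ if and only if $p$ belongs to
$$\mathcal{M}=\{2,3,5,7,11,13,17,19,23,29,31,41,47,59,71\},$$
the set of primes dividing the order of the Monster.} \bigskip

These are the primes for which Deuring's two class number formulas merge into one (see \cite{mo}, Section 1). \bigskip

\noindent {\bf Theorem 1.} {\it There is a constant $d_0$ with the following property. Let $|d_K|>d_0$, let $f \ge 1$ be arbitrary, and let $j_1,\dots,j_h$ be the roots of $H_{-d}(x)$. Then $\Z[j_1,\dots,j_h]$ has finite index in $R_{\Omega_f}$, and a prime $p$ divides this index if and only if $p \in \mathcal{M}$ and $p$ does not split in $K$. The same is true of the ring generated by a suitable set of at most $5(\log d)^3$ of the roots.} \bigskip

\noindent {\bf Corollary.} {\it If $|d_K|>d_0$ and the fifteen primes in $\mathcal{M}$ split in $K$, then $R_{\Omega_f}=\Z[j_1,\dots,j_h]$ for every conductor $f$.} \bigskip

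Some fields must be excluded, for example those of class number one. I have not computed $d_0$, nor the powers to which the primes in $\mathcal{M}$ divide the index. \medskip

Before stating the result behind Theorem 1 we need two definitions. Put
\begin{equation}
\Lambda=(\log d)^{1/12}, \qquad L=e^{\Lambda}.
\end{equation}
Call $d$ {\it admissible} if $h(-d) \ge \sqrt{d}/(\log d)^2$ and at least $2\log d$ primes $\ell$ in $[5,L]$ satisfy $\left(\frac{-d}{\ell}\right)=1$. \medskip

When $K$ is fixed, it is classical that all large $d$ are admissible. To let $K$ vary we use the theorem of the 2026 preprint \cite{oa} (see also \cite{liu}): {\it no Dirichlet $L$-function has a zero with $\Re(s)>11/12$.} For the character $\chi$ of $K$ this gives $L(1,\chi) \gg 1/\log d$, so that $h(-d) \gg \sqrt{d}/(\log d \log\log d)$. By the explicit formula it also gives $\sum_{\ell \le L}\chi(\ell)\log \ell \ll L^{11/12}(\log dL)^2$. Since $L$ exceeds every power of $\log d$, {\it all large $d$ are admissible}. This is the only use made of \cite{oa}, and Theorems 2, 3 and 4 do not depend on it. \medskip

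An {\it oriented curve} of discriminant $-d$ is a pair $x=(E,\iota)$, where $E$ is an elliptic curve over an algebraically closed field and $\iota: \textsf{R}_{-d} \rightarrow \End(E)$ is an embedding which extends to no larger order. For an ideal $\fa$ prime to $f$ and to the characteristic, $\fa*x$ denotes $E/E[\fa]$ with the induced embedding. This defines an action of the class group $Cl(-d)$ on isomorphism classes. \bigskip

\noindent {\bf Theorem 2.} {\it There is an absolute constant $d_1$ with the following property. Let $d>d_1$ be admissible, and let $p$ be a prime which splits in $K$ or is not in $\mathcal{M}$. Let $x,y$ be oriented curves of discriminant $-d$ over $\overline{\F}_p$.}
\begin{enumerate}[(a)]
\item {\it If $j(\fa*x)=j(\fa*y)$ for all but at most $h/(\log d)^2$ classes $\fa$, then $x \cong y$.}
\item {\it There are at least $h/(\log d)^2$ classes $\fa$ for which $j(\fa*x) \neq 0,1728$.}
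\end{enumerate}

For one fixed $p$, the case of part (a) in which $y$ is a translate of $x$ is closely related to the mixing conjecture of Michel and Venkatesh. For that conjecture see \cite{emv}, \cite{kh}, \cite{bbk}, and the recent preprint of Kim \cite{kim}, which treats all conductors and also works with split primes and a count of pairs. The conjecture concerns one quaternion algebra at a time, whereas Theorem 1 requires all $p$ at once. The proof given here uses none of these mixing theorems. It rests on a form of Linnik's basic lemma and on the automorphisms of $PSL_2(\F_\ell)$, and may be viewed as a finite analogue of the joinings theorem of Einsiedler and Lindenstrauss \cite{el}. \medskip

Now let $d \equiv 7$ (mod $8$), so that $2=\wp_2\wp_2'$ in $K$. By \cite{lm} and \cite{mo} there are conjugate algebraic integers $\pi,\xi$ with
$$\Omega_f=\Q(\pi)=\Q(\xi), \quad \pi^4+\xi^4=1, \quad (\pi)=\wp_2, \quad (\xi)=\wp_2'.$$
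Their minimal polynomial is denoted by $b_d(x)$. The Frobenius automorphism $\tau_d$ of $\wp_2$ acts on $\pi$ by the $2$-adic function $F(z)=(-1+\sqrt{1-z^4})/z^2$, so the numbers $\pi_i=\pi^{\tau_d^i}=F^i(\pi)$ form a periodic orbit. For these generators there are no exceptional primes and no exceptional fields. \bigskip

\noindent {\bf Theorem 3.} {\it For every positive $d \equiv 7$ (mod $8$) and every $m$ with $2^m>d$,}
$$R_{\Omega_f}=\Z\left[\frac{\pi\xi}{2},\ \pi,\ F(\pi),\dots,F^m(\pi)\right].$$

The same arguments decide the three parts of the conjecture in Section 4 of \cite{mo}. \bigskip

\noindent {\bf Theorem 4.} {\it The exact power of $2$ dividing $\textrm{disc}(b_d(x))$ is $2^{3h(h-1)}$, and every odd prime factor of $\textrm{disc}(b_d(x))$ is at most $d$. For composite $d$ the largest prime factor need not have the form $d-2^k$.} \bigskip

Section 2 translates questions about rings of integers into questions about oriented curves in characteristic $p$. Sections 3 and 4 contain the proof of Theorem 2. Theorem 1 is deduced in Section 5, and Theorems 3 and 4 are proved in Section 6.

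\section{A criterion for maximality at $p$.}

For an oriented curve $x=(E,\iota)$ we write $\omega=\iota(\sqrt{-d})$. The action of $Cl(-d)$ is free. Indeed, if $\fa*x \cong x$, then $E[\fa]$ is the kernel of an endomorphism commuting with $\omega$, and this endomorphism lies in $\iota(\textsf{R}_{-d})$ and generates $\fa$. In characteristic $p$ the order acts on the tangent space of $E$ through a homomorphism to $\overline{\F}_p$. This {\it tangent character} is constant on each orbit. \medskip

We will use the following observation several times (compare \cite{gz} and \cite{ka}). Suppose $E$ is defined over $\overline{\F}_p$ and $\omega_1,\omega_2 \in \End(E)$ both have square $-d$. If $m=\deg(\omega_1-\omega_2)$, then $\deg(\omega_1+\omega_2)=4d-m$. The commutator of $\omega_1$ and $\omega_2$ equals $(\omega_1-\omega_2)(\omega_1+\omega_2)$ and kills the tangent space. Hence
\begin{equation}
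\deg(\omega_1\omega_2-\omega_2\omega_1)=m(4d-m) \equiv 0 \ (\textrm{mod} \ p).
\end{equation}

Fix $p$, write $f=p^kf'$ with $p \nmid f'$, and put $-d'=d_Kf'^2$. Let $W \subset \mathbb{C}_p$ be the ring of Witt vectors of $\overline{\F}_p$. Congruences in $\mathbb{C}_p$ are taken modulo the maximal ideal. Call two embeddings $\sigma,\sigma':\Omega_f \rightarrow \mathbb{C}_p$ {\it equivalent} if they are congruent on $R_{\Omega_f}$, that is, if they differ by an element of the inertia group. The discrete valuation ring $\mathfrak{o}=W[\sigma R_{\Omega_f}]$ does not depend on $\sigma$. \bigskip

\noindent {\bf Lemma 5.} {\it A subring $A$ of $R_{\Omega_f}$ has finite index prime to $p$ if the following conditions hold:}
\begin{enumerate}[(i)]
\item {\it two embeddings which are congruent on $A$ are equivalent;}
\item {\it $W[\sigma A]=\mathfrak{o}$ for every embedding $\sigma$.}
\end{enumerate}

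\noindent {\it Proof.} The ring $R_{\Omega_f}\otimes W$ is a product of copies of $\mathfrak{o}$, one for each equivalence class. The subring $A \otimes W$ is finite over $W$, and is therefore a product of local rings. By (i) the factors $\mathfrak{o}$ lie over distinct maximal ideals of $A \otimes W$, so $A \otimes W$ contains their idempotents. By (ii) it contains each factor. $\square$ \bigskip

Fix an oriented curve $x_0$ of discriminant $-d$ over $\overline{\Q}$. The roots of $H_{-d}(x)$ are the numbers $j_\fa=j(\fa*x_0)$. The field of moduli of $x_0$ is $\Omega_f$, and its conjugates $x_0^\sigma$ are the $2h$ oriented curves over $\mathbb{C}_p$. They form two orbits, corresponding to the two embeddings of $K$, and these orbits are interchanged by $\omega \rightarrow -\omega$. By Deuring's reduction theory \cite{d1}, $x_0^\sigma$ reduces to an oriented curve $x_\sigma$ of discriminant $-d'$ over $\overline{\F}_p$, which is ordinary exactly when $p$ splits in $K$. Reduction commutes with the action of ideals, so
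\begin{equation}
\sigma(j_\fa) \equiv j(\fa*x_\sigma).
\end{equation}

\noindent {\bf Lemma 6.} {\it If $x_\sigma \cong x_{\sigma'}$, then $\sigma$ and $\sigma'$ are equivalent.} \medskip

\noindent {\it Proof.} If $p$ is unramified in $K$, the substitution $\omega \rightarrow -\omega$ changes the tangent character of $\textsf{R}_{-d'}$. The two orbits then reduce to disjoint sets, so $\sigma=\sigma'$ on $K$. If $p$ is ramified in $K$, we can arrange this by changing $\sigma'$ by an element of inertia, which does not change $x_{\sigma'}$. Thus $\sigma'=\sigma g$ with $g \in \textrm{Gal}(\Omega_f/K)=Cl(-d)$. Since $Cl(-d')$ acts freely, $g$ has trivial image in $Cl(-d')$. Hence $g$ lies in $\textrm{Gal}(\Omega_f/\Omega_{f'})$, and this extension is totally ramified at the primes over $p$. $\square$ \bigskip

\noindent {\bf Lemma 7.} {\it Assume that $p$ is odd or splits in $K$. Let $E/\mathbb{C}_p$ have endomorphism ring $\textsf{R}_{-d}$ and reduction $\bar E$.}
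\begin{enumerate}[(a)]
\item {\it If $j(\bar E) \neq 0,1728$, then $W[j(E)]=\mathfrak{o}$.}
\item {\it If $p$ is odd and $E$ has a Legendre parameter $\lambda \in \mathfrak{o}$, then $W[\lambda]=\mathfrak{o}$.}
\end{enumerate}

\noindent {\it Proof.} Let $t$ be the parameter of $E$ in the universal deformation ring $W[[T]]$ of $\bar E$. We first check that $W[t]$ is integrally closed and that its fraction field contains $K$. If $p$ splits, we may take $1+t$ to be the Serre--Tate parameter, which is a root of unity \cite{katz}. Otherwise $E$ is a quasi-canonical lift of level $k$. By \cite{gr} (see also \cite{we}), it is defined over the integers of a local ring class field over $K \cdot W[1/p]$, and $t$ is a uniformizer there when $k \ge 1$. For $k=0$ it is defined over $W[\sqrt{-d}]$, which is $W$ unless $p \mid d$. If $p \mid d$, then $t$ is again a uniformizer. For otherwise $E$ would be constant modulo $p$, while $\omega$ acts on its tangent space by a uniformizer.

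In case (a) the function $j$ is a coordinate on the deformation space, and in case (b) so is $\lambda$. The ring in question is therefore $W[t]$. It lies in $\mathfrak{o}$, is integrally closed, and has a fraction field containing $K(j(E))$. Hence it equals $\mathfrak{o}$. $\square$

\section{Counting oriented curves.}

In this section $p \notin \mathcal{M}$, so that $p \ge 37$, and $X$ is an orbit of supersingular oriented curves of discriminant $-d$ over $\overline{\F}_p$. Thus $|X|=h$ and $p \nmid f$. For each odd prime $\ell$ with $\left(\frac{-d}{\ell}\right)=1$ we fix one ideal $\fl$ of norm $\ell$. The letter $\fn$ denotes a product of powers of these ideals and $N$ its norm, so $E[\fn]$ is cyclic of order $N$. As usual, $\tau(n)$ is the number of divisors of $n$, and $\psi(n)=n\prod_{q \mid n}(1+1/q)$. Here and in Section 4 all implied constants are absolute. \medskip

The following is a version of Linnik's basic lemma (compare \cite{emv}). We need it for arbitrary conductors and with only a logarithmic loss. \bigskip

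\noindent {\bf Lemma 8.} {\it The number of pairs $(x_1,x_2) \in X^2$ for which $(E_1,E_1[\fn]) \cong (E_2,E_2[\fn])$ is}
$$O\left(\frac{d(\log d)^5}{pN}+d^{3/5}\right).$$

\noindent {\it Proof.} Each pair comes from a triple $(E,\omega_1,\omega_2)$ in which $\omega_1-\omega_2$ kills both the tangent space and the common subgroup $E[\fn]$. Hence $pN$ divides $m=\deg(\omega_1-\omega_2)$. The values $m=0$ and $m=4d$ contribute at most $2h$ pairs.

Fix $m$ with $0<m<4d$, and put $\Delta=m(4d-m)$. The $\omega_i$ generate $\End(E) \otimes \Q$, with a multiplication table determined by $m$. By the Skolem--Noether theorem, any two triples with this $m$ are related by an isogeny respecting both $\omega_i$. Fix one of them. Up to a Frobenius twist, any other is determined by one vertex, for each prime $q \neq p$, in the tree of lattices in $T_q(E)\otimes \Q$. This vertex lies in the subtree $Z_q$ of lattices which are stable under both copies of $\textsf{R}_{-d}$. If $Z_q$ contains two vertices at distance $e$, then the $\omega_i$ have a common eigenline modulo $q^e$, and $q^e \mid \Delta$ by (2). Thus $Z_q$ has diameter at most $v_q(\Delta)$.

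Let $Z^{(i)}$ be the set of vertices stable under both copies of $\Z_q+q^iR_K\Z_q$, so that $Z_q=Z^{(v_q(f))}$. For one copy, the stable vertices are those within distance $i$ of a vertex, an edge or a line. Let $i_0$ be least with $Z^{(i_0)}$ nonempty. Then $Z^{(i_0)}$ is a path. This is clear if $i_0=0$. If $i_0>0$ and a vertex had three neighbors in $Z^{(i_0)}$, both orders would act by scalars modulo $q$ there, and the vertex would lie in $Z^{(i_0-1)}$. Moreover, for $i \ge i_0$, if $w \in Z^{(i+1)} \setminus Z^{(i)}$, then the neighbor of $w$ in the direction of $Z^{(i)}$ lies in $Z^{(i)}$, by convexity of the two stable sets. With $r=v_q(f)-i_0$, the set $Z_q$ therefore lies within distance $r$ of a path. So
$$|Z_q| \le v_q(\Delta)+1 \ \ \textrm{if} \ r=0, \qquad |Z_q| \le 3q^r(v_q(\Delta)+1) \ \ \textrm{if} \ r>0.$$
Also $q^{2r} \mid m$, since the $\omega_i/q^r$ stabilize a common lattice. Finally, let $\ell^e \, \| \, N$. Then $Z_\ell$ is a segment of the line belonging to $\omega_1$, and it must contain both the chosen vertex and its translate by $\fl^e$. This leaves at most $v_\ell(\Delta)-e+1$ choices.

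Put $g=\prod q^r$. Then $g \mid f$ and $g^2pN \mid m$, and there are at most $2g\tau(g)^2\tau(m/N)\tau(4d-m)$ triples for this $m$. With $Q=pN$ and $D=4d/g^2$, the total is
$$\ll h+\sum_{g \mid f} g\,\tau(g)^6 \sum_{0<n<D/Q}\tau(n)\tau(D-Qn).$$
If $D \ge Q^2$, the inner sum is $O((D/Q)(\log d)^4)$. This follows from Cauchy's inequality and Shiu's bound \cite{sh}
$$\sum_{a \le D,\ a \equiv b \, (Q)}\tau(a)^2 \ll \frac{D(\log D)^3}{\varphi(Q)}, \qquad (b,Q)=1, \ \ Q \le \sqrt{D};$$
when $p \mid D$ we first divide $D$ and $Q$ by $p$. Since $\sum_{g \mid f}\tau(g)^6/g \ll \log d$, these $g$ give the first term of the lemma. If $D<Q^2$, then $gD/Q \le 2\sqrt{d}$, and the divisor bound gives the second term. $\square$ \bigskip

We put a probability measure on isomorphism classes of pairs $(E,C)$, where $E$ is supersingular and $C$ is cyclic of order $N$. Choose $E$ with probability $24/((p-1)|\Aut(E)|)$, and then choose $C$ uniformly. The primary parts of $C$ are independent once $E$ is given. Each class has probability between $4/((p-1)\psi(N))$ and $12/((p-1)\psi(N))$. For a fixed $E$, the classes represented by a proportion $\delta$ of the subgroups $C$ have total probability at most $\delta$. \medskip

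From now until the end of Section 4, $d$ is admissible and sufficiently large. \bigskip

\noindent {\bf Corollary 9.} {\it Let $pN \le d^{1/4}$, and let $\mathcal{B}$ be a set of pairs $(E,C)$ of probability at most $\delta$. Then the proportion of $x \in X$ with $(E,E[\fn]) \in \mathcal{B}$ is at most $L\sqrt{\delta}$.} \medskip

\noindent {\it Proof.} The set $\mathcal{B}$ has at most $\delta p\psi(N) \ll \delta pN\log d$ elements. By Cauchy's inequality and Lemma 8, the square of the number of such $x$ is $\ll \delta d(\log d)^6 \le \delta h^2(\log d)^{10}$. $\square$ \bigskip

We also need the Ramanujan bound in weight $2$, in the following form (see \cite{cl}). Consider functions on supersingular curves with a basis of the $n$-torsion, and let $\ell \nmid pn$. On the orthogonal complement of the functions of the Weil pairing, the operator which averages over cyclic isogenies of degree $\ell^e$ has norm at most
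$$\rho(\ell^e)=\ell^{-e/2}\left(1+e\,\frac{\ell-1}{\ell+1}\right).$$
Determinants of maps $E[n] \rightarrow E^*[n]$ are taken with respect to the Weil pairings. \bigskip

\noindent {\bf Lemma 10.} {\it Let $E,E^*$ be supersingular, let $p \nmid n$, and let $M \ge (Lpn)^{16}$ be a prime power prime to $pn$.}
\begin{enumerate}[(a)]
\item {\it The number of cyclic isogenies $E \rightarrow E^*$ of degree $M$ which induce a given isomorphism $E[n] \rightarrow E^*[n]$ of determinant $M$ is}
$$\left(1+O(L^{-1})\right)\frac{24\,\psi(M)}{(p-1)|SL_2(\Z/n\Z)|}.$$
\item {\it Let $G \subset E$ be cyclic of order $n$, and let $\nu \in \{1,p\}$ with $(n,\nu) \neq (1,1)$. The proportion of cyclic subgroups $S \subset E$ of order $M$ for which $j(E/(G+S))=j(E/S)^\nu$ is at most $\kappa$, where $\kappa<1$ is an absolute constant.}
\end{enumerate}

\noindent {\it Proof.} In (a) the functions of the Weil pairing give the main term. The error is $O(\psi(M)\rho(M))$, and $pn^3\rho(M) \ll pn^3M^{-1/4} \le 1/L$.

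By (a), the curve $E/S$ together with the image of $G$ is distributed according to our measure, up to a factor $1+O(1/L)$. So for (b) it is enough to bound the probability that a random pair $(E,G)$ satisfies $j(E/G)=j(E)^\nu$. If $n>1$, the averaging operator of degree $n$ has norm at most $\rho(2)=2\sqrt{2}/3$ on functions of mean zero. The curves with invariants $j(E)$ and $j(E)^\nu$ have the same probability $\mu \le 12/(p-1) \le 1/3$. Hence the chance of passing from the first to the second is at most $\mu+\rho(2)(1-\mu)<0.97$. If $n=1$, we need the probability that $j(E) \in \F_p$. This is less than $1$ by Ogg's theorem. It tends to $0$ as $p \rightarrow \infty$, since there are $O(\sqrt{p}\log p)$ supersingular invariants in $\F_p$. $\square$

\section{Recovering an oriented curve from its orbit.}

For an oriented curve $x$ write $C_\ell(x)=E[\fl]$. This is a point of the projective line $\PP(E[\ell])$. \bigskip

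\noindent {\bf Lemma 11.} {\it Let $x=(E,\iota)$ and $y=(E,\iota')$, and let $\phi \in \End(E)$. Suppose that $\phi\, C_\ell(x)=C_\ell(y)$ for a set of primes $\ell$ whose product exceeds $4d\deg\phi$. Then $\omega'\phi=\phi\omega$.} \medskip

\noindent {\it Proof.} The endomorphism $\omega'\phi-\phi\omega$ has degree at most $4d\deg\phi$ and kills each of these groups $C_\ell(x)$. $\square$ \bigskip

For two bijections between finite sets, let $\dist$ be the proportion of points at which they differ. This metric is unchanged by composition with bijections on either side. For $\ell \ge 5$, distinct projective maps between lines over $\F_\ell$ have distance at least $2/3$. Put $\varepsilon=1/100$. \bigskip

\noindent {\bf Lemma 12.} {\it Let $V,V^*$ be planes over $\F_\ell$, where $\ell \ge 5$ is prime, and let $\alpha,\beta$ be arbitrary permutations of $\PP(V),\PP(V^*)$. Call an isomorphism $g:V \rightarrow V^*$ matched if $\dist(\beta g,g'\alpha) \le \varepsilon$ for some isomorphism $g'$. If more than half of the elements of some coset $g_0SL(V)$ are matched, then $\dist(\alpha,\phi) \le 3\varepsilon$ for some $\phi \in GL(V)$.} \medskip

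\noindent {\it Proof.} Every $u \in SL(V)$ has the form $g_1^{-1}g_2$ with both $g_i$ matched. Hence
\begin{equation}
\alpha u\alpha^{-1}=(\beta g_1\alpha^{-1})^{-1}(\beta g_2\alpha^{-1}) \ \ \textrm{is within} \ 2\varepsilon \ \textrm{of} \ \ g_1'^{-1}g_2'.
\end{equation}
Let $r(u)$ be the unique element of $PGL(V)$ within $2\varepsilon$ of $\alpha u\alpha^{-1}$. Since $6\varepsilon<2/3$, the map $r$ is a homomorphism, and its kernel is $\{\pm1\}$. It therefore induces an automorphism of $PSL(V)$. Every such automorphism is conjugation by some $\phi \in GL(V)$.

Put $\alpha_0=\phi^{-1}\alpha$, so that $\dist(\alpha_0u,u\alpha_0) \le 2\varepsilon$ for all $u$. If $\alpha_0C \neq C$, then $\alpha_0uC=u\alpha_0C$ for a proportion at most $1/\ell$ of the $u$, because $SL(V)$ is doubly transitive. Averaging over $u$ gives $(1-1/\ell)\,\dist(\alpha_0,1) \le 2\varepsilon$. $\square$ \bigskip

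\noindent {\it Proof of Theorem 2.} \medskip

Choose a set $\mathcal{L}_0$ of $\lceil \log d \rceil$ primes $\ell \neq p$ as in the definition of admissibility. The product of any $\frac{1}{11}\log d$ or more of them exceeds $d^2$, since $d$ is large. Fix one curve for each $j$-invariant, and choose representatives $x_\fa,y_\fa$ of $\fa*x,\fa*y$ on these curves. The hypothesis of (a) has the following consequence: \medskip

\noindent $(*)$ \ {\it For any set of $o((\log d)^2)$ ideals $\mathfrak{b}$, all but $o(h)$ classes $\fa$ satisfy $j(x_{\fa\mathfrak{b}})=j(y_{\fa\mathfrak{b}})$ for every $\mathfrak{b}$ in the set.} \medskip

Suppose first that $p$ splits in $K$ or that $p>L^6$. Call a curve special if it has an endomorphism of degree at most $L^2$ which is not in $\Z$. If $p$ splits, no $x_\fa$ is special, because its endomorphism ring is $\textsf{R}_{-d}$. In any case there are at most $\sum_{e \le 4L^2}h(-e) \le 16L^4$ special curves. If $p>L^6$ does not split, Lemma 8 with $N=1$ and Cauchy's inequality therefore show that only $o(h)$ of the $x_\fa$ are special. This proves (b) in these cases.

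For (a), use $(*)$ to choose $\fa$ so that $x_\fa$ and $y_\fa$ lie on the same non-special curve $E$, and $E/C_\ell(x_\fa) \cong E/C_\ell(y_\fa)$ for all $\ell \in \mathcal{L}_0$. One of these two $\ell$-isogenies, followed by the dual of the other, has degree $\ell^2$ and so equals $\pm \ell$. Hence $C_\ell(x_\fa)=C_\ell(y_\fa)$. Lemma 11 with $\phi=1$ gives $x_\fa=y_\fa$, and so $x \cong y$. \medskip

From now on the curves are supersingular, $p \notin \mathcal{M}$, and $p \le L^6$. Put $t_i=\lceil \Lambda^i \rceil$. Every level $N$ to which we apply Corollary 9 will be $e^{O(\Lambda^{11})}$, so the condition $pN \le d^{1/4}$ holds by (1). We will construct permutations which carry $C_\ell(x_\fa)$ to $C_\ell(y_\fa)$, show that they are nearly projective, and then show that they come from one isogeny. \medskip

\noindent {\it Step 1. The permutations.} Set aside $t_2+1$ primes of $\mathcal{L}_0$, and let $\mathcal{L}$ be the set of the others. From the primes set aside form ideals $\fm_1,\dots,\fm_{t_2}$ and $\fm$, each a power of a different $\fl$. We take the norms of the $\fm_i$ in $[L^{144},L^{145}]$, and the norm $M$ of $\fm$ in $[L^{17t_4},L^{17t_4+1}]$. Thus $M=e^{O(\Lambda^5)}$.

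The {\it frame} of an oriented curve is the tuple $S=(S_i)$, where $S_i=E[\fm_i]$. It assigns to each $C \in \PP(E[\ell])$ the word
$$w_S(C)=\big(j(E/(C+S_i))\big)_{1 \le i \le t_2}.$$
Call $S$ {\it separating} if $w_S$ is injective for every $\ell \in \mathcal{L}$. If $C \neq C'$, the isogeny $E/C \rightarrow E \rightarrow E/C'$ is cyclic of degree $\ell^2$. By Lemma 10(b), a random tuple $S$ has $w_S(C)=w_S(C')$ with probability at most $\kappa^{t_2}$. So it fails to be separating with probability at most $L^4\kappa^{t_2}$. By Corollary 9, all but $o(h)$ members of each orbit have separating frames.

Using $(*)$, we find that at least half of the classes $\fa$ have the following two properties. First, the frames of $x_\fa,y_\fa,x_{\fa\fm},y_{\fa\fm}$ are separating. Second, $j(x_{\fa\mathfrak{b}})=j(y_{\fa\mathfrak{b}})$ for $\mathfrak{b}=1,\fm,\fl\fm_i,\fl\fm\fm_i$, for all $\ell \in \mathcal{L}$ and all $i$. There are $e^{O(\Lambda^3)}$ possibilities for the two curves and four frames involved. Hence there is a set $Y$ of such classes with
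\begin{equation}
|Y| \ge h\,e^{-O(\Lambda^3)},
\end{equation}
on which these data are constant. Thus for $\fa \in Y$, the pair $x_\fa,y_\fa$ lies on a fixed curve $E$ and has fixed frames $S,S'$. Likewise $x_{\fa\fm},y_{\fa\fm}$ lie on a fixed curve $E^*$ and have fixed frames.

For $\ell \in \mathcal{L}$, the relation $w_S(C)=w_{S'}(C')$ is a partial bijection of $\PP(E[\ell])$. Extend it to a permutation $\alpha_\ell$. Define a permutation $\beta_\ell$ of $\PP(E^*[\ell])$ in the same way. The word of $C_\ell(x_\fa)$ is $(j(x_{\fa\fl\fm_i}))_i$, so for $\fa \in Y$,
\begin{equation}
\alpha_\ell\, C_\ell(x_\fa)=C_\ell(y_\fa), \qquad \beta_\ell\, C_\ell(x_{\fa\fm})=C_\ell(y_{\fa\fm}).
\end{equation}
Choose isogenies of oriented curves $\gamma_\fa:x_\fa \rightarrow x_{\fa\fm}$ and $\gamma'_\fa:y_\fa \rightarrow y_{\fa\fm}$ belonging to $\fm$. Both are cyclic isogenies $E \rightarrow E^*$ of degree $M$, and (6) gives
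\begin{equation}
\beta_\ell\gamma_\fa\, C_\ell(x_\fa)=\gamma'_\fa\alpha_\ell\, C_\ell(x_\fa), \qquad \ell \in \mathcal{L}.
\end{equation}

\noindent {\it Step 2. The relation (7) holds at most points.} Call a pair $(\gamma,\gamma')$ of cyclic isogenies $E \rightarrow E^*$ of degree $M$ {\it good} if
\begin{equation}
\dist(\beta_\ell\gamma,\gamma'\alpha_\ell) \le \varepsilon
\end{equation}
for all $\ell \in \mathcal{L}$ with fewer than $t_6$ exceptions. Fix a pair which is not good, together with $t_6$ of its exceptional primes. Independent random points on the corresponding lines satisfy (7) with probability at most $(1-\varepsilon)^{t_6}$. By Corollary 9, this pair equals $(\gamma_\fa,\gamma'_\fa)$ for at most $hL(1-\varepsilon)^{t_6/2}$ classes $\fa \in Y$. There are only $O(M^2)=e^{O(\Lambda^5)}$ pairs. We may therefore delete from $Y$ all classes whose pair is not good, and (5) still holds.

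Let $\Gamma=\{\gamma_\fa:\fa \in Y\}$. Each $\gamma \in \Gamma$ belongs to a good pair $(\gamma,\gamma')$. The pairs $(E,\ker\gamma)$ have total probability at most $|\Gamma|/M$, so Corollary 9 and (5) give
\begin{equation}
|\Gamma| \ge Me^{-O(\Lambda^3)}.
\end{equation}

\noindent {\it Step 3. The permutations are nearly projective.} Call $\ell \in \mathcal{L}$ {\it poor} if at most half of the isomorphisms $E[\ell] \rightarrow E^*[\ell]$ of determinant $M$ are matched for $\alpha_\ell,\beta_\ell$. Suppose there are $t_4t_6$ poor primes, and divide them into $t_6$ blocks of size $t_4$. By (8), each $\gamma \in \Gamma$ is matched at every prime of at least one block. Apply Lemma 10(a), with $n$ the product of the primes in a block. This gives $|\Gamma| \ll t_6M2^{-t_4}$, contradicting (9). So by Lemma 12, for all but $O(\Lambda^{10})$ primes $\ell \in \mathcal{L}$ there is a $\phi_\ell \in GL(E[\ell])$ with
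\begin{equation}
\dist(\alpha_\ell,\phi_\ell) \le 3\varepsilon.
\end{equation}

\noindent {\it Step 4. The maps $\phi_\ell$ come from one endomorphism.} Fix $\gamma_1 \in \Gamma$. The endomorphisms $\hat\gamma_1\gamma$, for $\gamma \in \Gamma$, have degree $M^2$. An imaginary quadratic field has at most $6\tau(M^2)$ integers of this norm, so by (9) they do not all commute. Choose $u=\hat\gamma_1\gamma_2$ and $v=\hat\gamma_1\gamma_3$ with $uv \neq vu$. Define $u',v'$ in the same way from good partners $\gamma_1',\gamma_2',\gamma_3'$.

By (4), (8) and (10), we have $\dist(\phi_\ell u\phi_\ell^{-1},u') \le 8\varepsilon$ for all but $O(\Lambda^{10})$ primes in $\mathcal{L}$. The two maps are then projectively equal. Both have determinant $M^2$, so they agree up to sign on $E[\ell]$. The same holds for $v$ and $v'$. Since $\Lambda^{10}=o(\log d)$, we may change the signs of $u',v'$ and find a set $\mathcal{L}' \subset \mathcal{L}$ of at least $\frac{1}{5}\log d$ primes which satisfy (10), do not divide $\deg(uv-vu)$, and for which
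$$\phi_\ell u=u'\phi_\ell, \quad \phi_\ell v=v'\phi_\ell \quad \textrm{on} \ E[\ell].$$

Consider the linear map $\phi \rightarrow (\phi u-u'\phi,\ \phi v-v'\phi)$ on $\End(E) \cong \Z^4$. In a reduced basis its matrix has entries of size $(pM)^{O(1)}=e^{O(\Lambda^5)}$. Since $\End(E)/\ell=\End(E[\ell])$, its $4 \times 4$ minors are divisible by every $\ell \in \mathcal{L}'$, and so they vanish. By Cramer's rule the kernel contains a primitive element $\phi$ with
$$\deg\phi=e^{O(\Lambda^5)}.$$
For $\ell \in \mathcal{L}'$, the nonzero matrix $\phi_\ell^{-1}\phi$ commutes with $u$ and $v$, which do not commute modulo $\ell$. It is therefore a scalar. Hence $\dist(\alpha_\ell,\phi) \le 3\varepsilon$ for all $\ell \in \mathcal{L}'$. \medskip

\noindent {\it Step 5. The endomorphism respects the orientations.} Divide $\mathcal{L}'$ into blocks of size $t_4$, discarding a remainder. For independent random points $C_\ell$, the probability that $\alpha_\ell C_\ell \neq \phi\, C_\ell$ for at least half of the primes of a given block is at most $2^{t_4}(3\varepsilon)^{t_4/2} \le 2^{-t_4}$. By Corollary 9 and (5), there is an $\fa \in Y$ for which this happens in no block, when $C_\ell=C_\ell(x_\fa)$. By (6), $\phi\, C_\ell(x_\fa)=C_\ell(y_\fa)$ for at least $\frac{1}{11}\log d$ primes. Lemma 11 shows that $\phi$ is an isogeny of oriented curves $x_\fa \rightarrow y_\fa$. \medskip

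\noindent {\it Step 6. The isogeny is an isomorphism.} Since $\phi$ is primitive, its degree is $n\nu$, where $p \nmid n$ and $\nu \in \{1,p\}$, and its separable part is cyclic of degree $n$. Transport $\phi$ by ideals prime to $npf$. This shows that the curve $E_{\mathfrak{b}}$ underlying any $x_{\mathfrak{b}}$ has a cyclic subgroup $G$ of order $n$ such that
\begin{equation}
j\big(E_{\mathfrak{b}}/(G+E_{\mathfrak{b}}[\mathfrak{c}])\big)=j(y_{\mathfrak{bc}})^\nu \quad \textrm{for all} \ \mathfrak{c} \ \textrm{prime to} \ npf.
\end{equation}
Suppose $(n,\nu) \neq (1,1)$. Take $t_6$ primes of $\mathcal{L}_0$ which do not divide $n$. Let $\mathfrak{c}_i$ be powers of the corresponding ideals, with norms in $[(Lpn)^{16},L(Lpn)^{16}]$. Their product has norm $e^{O(\Lambda^{11})}$. By $(*)$ and (11), for all but $o(h)$ classes $\mathfrak{b}$ there is a cyclic $G$ of order $n$ with
\begin{equation}
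j\big(E_{\mathfrak{b}}/(G+E_{\mathfrak{b}}[\mathfrak{c}_i])\big)=j\big(E_{\mathfrak{b}}/E_{\mathfrak{b}}[\mathfrak{c}_i]\big)^\nu, \quad 1 \le i \le t_6.
\end{equation}
By Lemma 10(b), the existence of such a $G$ has probability at most $\psi(n)\kappa^{t_6}$. Since $\psi(n)=e^{O(\Lambda^5)}$, Corollary 9 shows that it holds for only $o(h)$ classes. This contradiction gives $\deg\phi=1$, which proves (a).

If (b) failed, then (12) would hold with $(n,\nu)=(1,p)$ for all but $o(h)$ classes, since $0$ and $1728$ lie in $\F_p$. This is impossible for the same reason. $\square$

\section{The ring generated by the singular moduli.}

\noindent {\it Proof of Theorem 1.} \medskip

Take $d_0$ so large that every $d>d_0$ is admissible, exceeds $d_1$ and $4 \cdot 71$, and satisfies $d>4L^2$. For each $p$, the number $d'$ of Section 2 is at least $|d_K|>d_0$. \medskip

Suppose that $p \in \mathcal{M}$ does not split in $K$. By Ogg's theorem, the image of $\Z[j_1,\dots,j_h]$ in any residue field of $R_{\Omega_f}$ over $p$ is $\F_p$. The residue field itself is larger. This is clear if $p$ is inert. If $p$ ramifies, the ideal of norm $p$ in $\textsf{R}_{-d'}$ is not principal, since $d'>4p$, and so it does not split completely in $\Omega_{f'}$. Thus no subring of $\Z[j_1,\dots,j_h]$ has finite index prime to $p$. \medskip

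It remains to find a set $T$ of at most $5(\log d)^3$ classes for which $A=\Z[j_\fa:\fa \in T]$ satisfies the conditions of Lemma 5 at every other prime. Choose $\lceil 4(\log d)^3 \rceil$ classes independently at random. Their images in each $Cl(-d')$ are also independent and uniform. \medskip

First let $p \le 4d$. If $\sigma,\sigma'$ are inequivalent, then $x_\sigma \not\cong x_{\sigma'}$ by Lemma 6. By (3) and Theorem 2(a), applied to $d'$, we have $\sigma(j_\fa) \not\equiv \sigma'(j_\fa)$ for a proportion at least $(\log d)^{-2}$ of all classes. The random choice misses all these classes with probability at most $d^{-4}$. In the same way, by Theorem 2(b) and Lemma 7(a), condition (ii) fails for a given $\sigma$ with probability at most $d^{-4}$. There are at most $4d$ primes to consider, and at most $2d^2$ conditions for each. So some choice satisfies all of them. Let $T$ consist of this choice together with the classes of $1$ and $\fl$, for one prime $\ell \le L$ with $\left(\frac{-d}{\ell}\right)=1$. \medskip

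Now let $p>4d$. Then $p$ is unramified in $\Omega_f$, so (ii) holds. By (2), two orientations of one curve satisfy $\omega_2=\pm\omega_1$. If $\sigma,\sigma'$ are congruent on $A$, it follows that $x_{\sigma'}$ is either $x_\sigma$ or $x_\sigma$ with the opposite orientation. In the second case $\fl*x_\sigma$ and $\bar\fl*x_\sigma$ have the same $j$-invariant. They also have the same tangent character, so they are isomorphic. Then $\fl^2$ is principal, which is impossible since $d>4\ell^2$. Hence $x_\sigma \cong x_{\sigma'}$, and (i) follows from Lemma 6. $\square$ \bigskip

For the finitely many excluded fields the same proof gives the stated criterion for $p$ to divide the index of $\Z[j_1,\dots,j_h]$, provided $d'$ is large. No hypothesis on $L$-functions is needed for these fields.

\section{Periodic orbits and the discriminant of $b_d(x)$.}

Let $d \equiv 7$ (mod $8$), and put $\xi_i=\xi^{\tau_d^i}$. We use the following facts from Sections 2--4 of \cite{mo}.
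\begin{enumerate}[(A)]
\item $\pi_{i+1}=(\xi_i^2-1)/\pi_i^2$ and $\pi_{i+2}=(\xi_i+1)/(\xi_i-1)$.
\item The curve $E_i: y^2=x(x-1)(x-\pi_i^4)$ has endomorphism ring $\textsf{R}_{-d}$. There is an isogeny $E_i \rightarrow E_{i+1}$ with kernel generated by $(1,0)$, given on the first coordinate by
$$x \rightarrow \frac{x(x-\pi_i^4)}{(1+\xi_i^2)^2(x-1)}.$$
\item If $a$ is one of the $h$ roots of $b_d(x)$ in $\mathbb{C}_2$ with $|a|_2<1$, then $a/2$ is a root of an integral polynomial congruent to $x^{2^n}+x$ modulo $2$, where $n$ is the period of $\pi$. Hence these $h$ numbers $a/2$ are pairwise incongruent.
\end{enumerate}

The isogenies in (B) fix the point $(0,0)$, so all their composites are cyclic, as in the recursive models of the curves $X_0(2^m)$ in \cite{elk}. Take $x_0=(E_0,\iota)$ in Section 2. The composite over any number of full periods is a cyclic endomorphism of $2$-power degree, and so generates a power of a prime $\mathfrak{q}$ over $2$. Therefore
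\begin{equation}
\ker(E_0 \rightarrow E_m)=E_0[\mathfrak{q}^m] \quad \textrm{for all} \ m \ge 1.
\end{equation}

\noindent {\it Proof of Theorem 3.} \medskip

Let $A$ be the ring on the right-hand side. The number $\pi\xi/2$ is a unit, so $A \subset R_{\Omega_f}$. We apply Lemma 5 at every prime. \medskip

Let $p$ be odd. Condition (ii) holds by Lemma 7(b), since $\pi^4 \in A$. The numbers $\pi_i$, $\xi_i$ and $1+\xi_i^2$ divide powers of $2$, so the curves and maps in (B) have good reduction. By (A) we have $1+\xi_i^2=2+\pi_i^2\pi_{i+1}$. If $\sigma,\sigma'$ are congruent on $A$, the two reductions of the chain $E_0 \rightarrow \cdots \rightarrow E_m$ therefore have the same curves and the same kernels. Write $x_\sigma=(E,\iota_1)$ and $x_{\sigma'}=(E,\iota_2)$, and put $\theta_i=\iota_i\big((1+\sqrt{-d})/2\big)$. By (13), $\theta_1-\theta_2$ kills a group of order $2^m$. Its degree is at most $d<2^m$, so $\theta_1=\theta_2$. Condition (i) now follows from Lemma 6. \medskip

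The prime $2$ is unramified in $\Omega_f$, so only (i) has to be checked there. The residue of $\sigma(\pi)$ shows which of $\sigma(\pi),\sigma(\xi)$ is a non-unit. Call this root $a$. The other root is congruent to $1$, because $\pi^4+\xi^4=1$. Hence $\sigma(\pi\xi/2) \equiv a/2$. By (C) this residue determines $a$, and therefore $\sigma$. $\square$ \bigskip

\noindent {\it Proof of Theorem 4.} \medskip

By (C), any two of the $h$ non-unit roots $a,a'$ of $b_d(x)$ in $\mathbb{C}_2$ satisfy $v_2(a-a')=1$. By (A), the unit roots are the numbers $(a+1)/(a-1)$, and
$$\frac{a+1}{a-1}-\frac{a'+1}{a'-1}=\frac{2(a'-a)}{(a-1)(a'-1)}$$
has valuation $2$. The remaining differences are units. Hence $v_2(\textrm{disc}(b_d(x)))=3h(h-1)$. \medskip

Let $p \nmid 2d$ divide the discriminant. Then $\sigma(\pi) \equiv \sigma'(\pi)$ for two distinct embeddings, which are inequivalent because $p$ is unramified. As above, $x_\sigma$ and $x_{\sigma'}$ lie on one curve $E$. We have $\omega_1 \neq \omega_2$ by Lemma 6. We also have $\omega_1 \neq -\omega_2$, since $E[\mathfrak{q}]$ is generated by $(1,0)$ for both orientations. So $n=\deg(\theta_1-\theta_2)$ satisfies $0<n<d$. By (2) with $m=4n$, the prime $p$ divides $n(d-n)$. Hence $p<d$. \medskip

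Finally, Table 1 of \cite{mo} gives $b_{15}(x+1)=x^4-x^2+4$, whose discriminant is $2^6 3^2 5^2$. Its largest prime factor is $5$, and $15-5$ is not a power of $2$. $\square$

\end{document}
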